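\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{open}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{constr}[thm]{}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\RF}{\widetilde F}
\newcommand{\CF}{\overline F}
\newcommand{\IE}{\mathrm{IE}_1}
\newcommand{\IO}{\mathrm{IOpen}}
\newcommand{\Desc}{\mathrm{Desc}}
\newcommand{\FLT}{\mathrm{FLT}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\Cl}{\operatorname{Cl}}

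\begin{document}

\title[Fermat and Catalan in bounded arithmetic]{Fermat's Last Theorem and Catalan's Conjecture for Every Fixed Exponent in Bounded Arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03F30 (Primary), 11D41, 11U10, 03H15, 03F20 (Secondary)}
\keywords{weak arithmetics, Fermat's Last Theorem, Catalan's Conjecture, descent}

\begin{abstract}
We show that for every $n\geq3$, Fermat's Last Theorem for the exponent $n$ is provable by bounded existential induction ($\IE$) and in Buss's theory $S^1_2$. In particular, it is provable in elementary function arithmetic and in Peano arithmetic. One level lower, for open induction and for $T^0_2$, this is known to fail. The theories $\IE$ and $S^1_2$ also prove Catalan's Conjecture for every fixed pair of exponents.

We do not formalize Wiles's proof. We show instead that the ring of a model of either theory has the same finite \'etale covers as $\Z$, even after a standard integer is inverted. A nonstandard solution therefore yields a standard Galois representation, to which the known theorems apply from outside the model.
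\end{abstract}

\maketitle

\section{Introduction}

How much induction does Fermat's Last Theorem (FLT) require? The question has been asked ever since the proof of Wiles \cite{Wil95,TW95}. McLarty \cite{McL11} founded the cohomological tools of that proof on finite order arithmetic, and Macintyre \cite{Mac11} outlined a programme for carrying it out in Peano arithmetic (PA). A conjecture of Friedman \cite{Fri99} predicts that elementary function arithmetic (EFA) is enough.

The question arises already for a single exponent, i.e., for the sentences
$$\FLT_n:\qquad(\forall x,y,z>0)\;x^n+y^n\neq z^n\qquad\qquad(n=3,4,5,\dots).$$
Most known results about them are negative. Shepherdson \cite{She64} showed that open induction ($\IO$) does not prove $\FLT_3$, and his model violates every $\FLT_n$. The unprovability of $\FLT_3$ was extended to Buss's theory $T^0_2$ by Ko\l odziejczyk \cite{Kol11}, and to open induction with a power function by Kovalyov \cite{Kov23}. Glivick\'y and Kala \cite{GK16} violated FLT at nonstandard exponents for a weak exponential added to a model of true arithmetic. They also showed that, under the ABC conjecture, Catalan's Conjecture holds for such exponentials.

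In the positive direction, Smith \cite{Smi92} proved $\FLT_n$ in the theory $\IE$ of bounded existential induction for a few small even exponents, such as $4$, $6$ and $10$. We know of no earlier proof that all the sentences $\FLT_n$ are theorems even of PA.

\medskip

In this paper we settle the case of fixed exponents. We prove that
$$\IE\vdash\FLT_n\quad\text{and}\quad S^1_2\vdash\FLT_n\qquad\text{for every }n\geq3$$
(Theorem \ref{thm:FLT}). By the results quoted above, these are the first theories with this property in the hierarchies
$$\IO\subseteq\IE\subseteq\mathrm{IE}_2\subseteq\dots\subseteq\mathrm I\Delta_0\qquad\text{and}\qquad T^0_2\subseteq S^1_2\subseteq T^1_2\subseteq\cdots.$$
It also follows that each $\FLT_n$ has extended Frege proofs of polynomial size (Corollary \ref{cor:EF}). The same two theories prove Catalan's Conjecture for every fixed pair of exponents (Theorem \ref{thm:Cat}), and they determine the rational points of every modular curve $X_0(N)$ of positive genus (Corollary \ref{cor:modular}). All these results are unconditional.

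The formal proofs depend on $n$. We do not show that EFA or PA proves the single sentence in which the exponent is quantified; see Section \ref{sect:variable}.

\medskip

We make no attempt to develop modular forms in a weak theory. We take the ring $R$ of a model and study it from outside, as an ordinary commutative ring. The main point (Theorem \ref{thm:etale}) is that for standard $N$, every finite \'etale cover of $R[1/N]$ comes from $\Z[1/N]$. So if $a^p+b^p+c^p=0$ in $R$ with $p$ standard, then the $p$-torsion of the nonstandard Frey curve is a representation of the \emph{standard} Galois group of $\Q$. By Serre's modularity conjecture, proved by Khare and Wintenberger, it is reducible. This gives a point on $X_0(4p)$, and a second use of Theorem \ref{thm:etale}, followed by a descent on heights, shows that the point is standard. The deep theorems are used only in the metatheory.

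\medskip

The number theory that we use has close precedents. Theorem \ref{thm:etale} adapts the Hermite--Minkowski theorem, and the local analysis of the Frey curve is Serre's \cite{Ser87}. The use of quotients of rank zero goes back to Mazur \cite{Maz77}. Stoll \cite{Sto07} used such quotients, and Helm and Voloch \cite{HV11} used modularity, to study adelic points of modular curves that survive finite descent. Steklov \cite{Ste26} treats Selmer sections of Fermat curves. These works do not concern provability. Moreover, adelic information alone does not suffice here, since a nonstandard integer may be divisible by every positive standard one. For Catalan's equation we follow the strategy of Mih\u ailescu \cite{Mih04,Mih06} as presented by Schoof \cite{Sch08}; its estimates become short when the unknowns are infinite.

\section{Preliminaries}

Exponents, primes, degrees and dimensions are always standard, except in Section \ref{sect:variable}. Algebraic notions such as ``finitely generated'' or ``integral'' have their ordinary meaning and are never interpreted inside a model.

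\begin{constr}
{\bf Arithmetical theories.}
We use the language $\langle0,1,+,\cdot,\leq\rangle$ and, as a base theory, the axioms for nonnegative parts of discretely ordered rings. An $\mathrm E_1$-formula is an open formula preceded by bounded existential quantifiers. The theories $\IO$ and $\IE$ add induction, with parameters, for open formulas and for $\mathrm E_1$-formulas, respectively. About $S^1_2$ we need only two facts \cite{Bus86}: it contains $\IO$, and for $\mathrm E_1$-formulas it proves polynomial induction, in which the step goes from $\lfloor v/2\rfloor$ to $v$.

To treat both theories at once, let $\Desc$ be $\IO$ together with the following scheme of descent, for all $\mathrm E_1$-formulas $\varphi$ with parameters:
\begin{equation}\label{eq:desc}
(\forall x>0)\bigl(\varphi(x)\to(\exists y)(0<2y\leq x\wedge\varphi(y))\bigr)\;\to\;(\forall x>0)\,\neg\varphi(x).
\end{equation}
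\end{constr}

\begin{lm}\label{lm:theories}
Both $\IE$ and $S^1_2$ prove $\Desc$.
\end{lm}

\begin{proof}
Assume the premise of \eqref{eq:desc}, and let $\varphi(a)$ hold with $a>0$. Consider the $\mathrm E_1$-formula
$$\psi(u):\quad(\exists x\leq a)\bigl(x>0\wedge\varphi(x)\wedge x(u+1)\leq a\bigr).$$
Then $\psi(0)$ holds, and $\psi(u)$ implies $\psi(v)$ for all $v\leq2u+1$. Either form of induction gives $\psi(a)$, which is absurd.
\end{proof}

\begin{constr}
{\bf The ring of a model.}
For the rest of the paper, fix $\B\models\Desc$. Let $R=B\cup-B$ be its ordered ring, $F$ the fraction field of $R$, $\RF$ the real closure of $F$, and $\CF=\RF(i)$ its algebraic closure. We regard $\overline\Q$ as a subfield of $\CF$. The field $\CF$ has a complex conjugation and an absolute value with values in $\RF$. We write $u=O(v)$ if $|u|\leq c|v|$ for some $c\in\N$. An element $u$ is \emph{finite} if $u=O(1)$, and \emph{infinitesimal} if $c|u|<1$ for all $c\in\N$. The finite elements of $R$ are the standard integers.

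By Shepherdson's theorem \cite{She64}, every element of $\RF$ has an integer part in $R$. Thus $R$ has division with remainder, and $R/mR=\Z/m\Z$ for $0<m\in\N$. For every prime $\ell$ we obtain a ring homomorphism
$$R\to\Z_\ell,\qquad r\mapsto r_\ell.$$
\end{constr}

The scheme \eqref{eq:desc} will be used only through the next lemma. In it, semialgebraic sets may have parameters in $\RF$, and ``bounded'' means bounded by an element of $\RF$.

\begin{lm}\label{lm:min}
Let $S\subseteq\RF^k$ and $h:S\to\RF$ be semialgebraic, with all the sets $\{s\in S;\,h(s)\leq c\}$ bounded. Suppose that $S\cap R^k\neq\emptyset$ and that $h\geq\varepsilon$ on $S\cap R^k$, where $0<\varepsilon\in\RF$. Then there is $s\in S\cap R^k$ such that $h(s)<2h(s')$ for all $s'\in S\cap R^k$.
\end{lm}

\begin{proof}
Passing to a sublevel set that meets $R^k$, we may assume that $S$ is bounded. Put $g=(h/\varepsilon)^2$. Every element of $\RF$ is definable in $\RF$ over $R$. So by Tarski's quantifier elimination, ``$s\in S$ and $g(s)\leq x$'' is an open condition with parameters in $R$. Writing elements of $R$ as differences, we see that
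$$\varphi(x):\quad(\exists s\in S\cap R^k)\;g(s)\leq x$$
is expressible in $\B$ by an $\mathrm E_1$-formula. By \eqref{eq:desc}, some $x>0$ satisfies $\varphi$ and is smaller than $2y$ for every $y>0$ satisfying $\varphi$. Let $s$ witness $\varphi(x)$. Given $s'$, take $y=\lfloor g(s')\rfloor+1\leq2g(s')$. Then $g(s)\leq x<4g(s')$.
\end{proof}

For $\IE$, the first assertion of the following lemma is due to Wilmers \cite{Wlm85}.

\begin{lm}\label{lm:bezout}
$R$ is a B\'ezout domain, and $\Q$ is algebraically closed in $F$.
\end{lm}

\begin{proof}
Let $a,b>0$. The positive elements of the ideal $(a,b)$ are the positive values of $ua+vb$ with $0\leq u<b$. By Lemma \ref{lm:min}, one of them, $d$, is smaller than twice any other. The least absolute remainders of $a$ and $b$ modulo $d$ lie in $(a,b)$ and have absolute value at most $d/2$. Hence they vanish, and $(a,b)=(d)$.

In particular, $R$ is integrally closed. If $t\in F$ is algebraic over $\Q$, then $mt$ is an algebraic integer for some $0<m\in\N$. So $mt$ is a finite element of $R$, and $t\in\Q$.
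\end{proof}

We shall use the following consequences without further comment.
\begin{itemize}
\item Finitely generated torsion-free modules over $R$ and over $R[1/N]$ are free.
\item A point $P\in\PP^k(F)$ has coordinates $x_j\in R$ generating the unit ideal. They are unique up to a common sign, and we put $H(P)=\max|x_j|$. This height is finite only if $P\in\PP^k(\Q)$.
\item For a number field $K$ we have $KF\cong K\otimes_\Q F$, and $K$ is algebraically closed in $KF$. The restriction map $\Gal(\CF/F)\to\Gal(\overline\Q/\Q)$ is surjective.
\item If $0\neq\gamma\in KF$ is integral over $R$, then its norm to $F$ lies in $R$, and so has absolute value at least $1$.
\end{itemize}

\section{General descent}\label{sect:general}

There are only finitely many number fields of given degree and discriminant, because their rings of integers have bases of bounded size. We run this argument over $R$. The multiplication table of a bounded basis then consists of finite elements, and hence of standard numbers. The first step is Hermite's reduction.

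\begin{lm}\label{lm:hermite}
Let $Q$ be a positive definite quadratic form on $\RF^d$. Then $R^d$ has a basis $b_1,\dots,b_d$ with $\prod_iQ(b_i)\leq2^{d(d-1)/2}\det Q$.
\end{lm}

\begin{proof}
We use induction on $d$, the case $d=1$ being clear. We have $Q(v)\geq\varepsilon\sum v_i^2$ for some $0<\varepsilon\in\RF$. Lemma \ref{lm:min} therefore gives $0\neq b_1\in R^d$ with $Q(b_1)<2Q(v)$ for all $0\neq v\in R^d$. The coordinates of $b_1$ are coprime, so $b_1$ is part of a basis.

Project $R^d$ onto the $Q$-orthogonal complement of $b_1$. The image is free of rank $d-1$ and has determinant $\det Q/Q(b_1)$. Take its basis $b_2',\dots,b_d'$ from the induction hypothesis. Using integer parts, lift $b'_i$ to $b_i=b_i'+t_ib_1\in R^d$ with $|t_i|\leq1/2$. Then
$$Q(b_i)\leq Q(b_i')+\tfrac14Q(b_1)\leq Q(b_i')+\tfrac12Q(b_i).$$
Thus $Q(b_i)\leq2Q(b_i')$, and the bound follows.
\end{proof}

\begin{thm}\label{thm:etale}
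Let $0<N\in\N$. Base change is an equivalence from the category of finite \'etale schemes over $\Z[1/N]$ to that of finite \'etale schemes over $R[1/N]$.
\end{thm}

\begin{proof}
A connected finite \'etale $\Z[1/N]$-algebra has the form $\OO_K[1/N]$ for a number field $K$. Its base change embeds in the field $K\otimes_\Q F$, so it is still connected. Hence the functor is fully faithful \cite[V.6.9]{SGA1}.

Now let $\Lambda$ be a finite \'etale $R[1/N]$-algebra. It is free, with a basis $e_1,\dots,e_d$. After multiplying the basis by a power of $N$, we may assume that $M=\bigoplus Re_i$ is closed under multiplication (it need not contain $1$). The characteristic polynomial of each $b\in M$ then has coefficients in $R$. The discriminant $D=\det(\Tr(e_ie_j))\in R$ is a unit of $R[1/N]$. So it divides a standard power of $N$, which makes it a standard integer and a unit of $\Z[1/N]$.

Let $\sigma_1,\dots,\sigma_d:\Lambda\to\CF$ be the $R$-algebra homomorphisms. They are permuted by complex conjugation, so
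$$Q(b)=\sum_j|\sigma_jb|^2$$
defines a positive definite form on $M\otimes_R\RF$ with determinant $|\det(\sigma_je_i)|^2=|D|$. For $0\neq b\in M$, some $\sigma_jb$ is nonzero. The product of the nonzero ones is, up to sign, a coefficient of the characteristic polynomial of $b$, and so it is a nonzero element of $R$. Hence $Q(b)\geq1$.

Take a basis $b_1,\dots,b_d$ of $M$ as in Lemma \ref{lm:hermite}. The numbers $Q(b_i)$ are at least $1$ and their product is finite. Therefore all $\sigma_jb_i$ are finite, and the elements
$$\Tr(b_i),\qquad\Tr(b_ib_j),\qquad\Tr(b_ib_jb_k)$$
of $R$ lie in $\Z$. The coordinates of $1$ and of $b_ib_j$ in our basis thus solve linear systems over $\Z$ with the matrix $(\Tr(b_ib_j))$. Its determinant is $D$, because $R^\times=\{\pm1\}$. It follows that $\Lambda_0=\bigoplus\Z[1/N]b_i$ is a subring of $\Lambda$. Its discriminant is a unit, so it is finite \'etale over $\Z[1/N]$, and $\Lambda=\Lambda_0\otimes_\Z R$.
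\end{proof}

Let $\X$ be a separated scheme of finite type over $\Z$, with generic fibre $X$. A point $P\in\X(R)$ determines a point of $X(F)$, again denoted $P$, and points $P_\ell\in\X(\Z_\ell)$ for all primes $\ell$. The following version of the Chevalley--Weil theorem ties them together.

\begin{pro}\label{pro:fibre}
Let $P\in\X(R)$ and let $Y\to X$ be finite \'etale. There is a finite \'etale $\Q$-scheme $W$ such that the fibres of $Y$ satisfy
$$Y_P\cong W_F\qquad\text{and}\qquad Y_{P_\ell}\cong W_{\Q_\ell}\quad\text{for every prime }\ell.$$
If $Y$ is a group scheme over $X$, or a torsor under a finite group scheme defined over $\Q$, then $W$ has the same structure and the isomorphisms respect it.
\end{pro}

\begin{proof}
For some $N$, the cover $Y$ and its additional structure extend to a finite \'etale cover of $\X_{\Z[1/N]}$. Pull it back along $P$ to $R[1/N]$. By Theorem \ref{thm:etale}, the result descends to $\Z[1/N]$, and so do the morphisms defining its structure. Let $W$ be the generic fibre. The isomorphisms arise by base change along $R[1/N]\to F$ and $R[1/N]\to\Q_\ell$. The latter map exists also when $\ell\mid N$.
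\end{proof}

We first apply this to abelian varieties. As usual, $\Sha(A)$ is the Tate--Shafarevich group, consisting of the classes in $H^1(\Q,A)$ that vanish at every place.

\begin{pro}\label{pro:rank0}
Let $A$ be an abelian variety over $\Q$ such that $A(\Q)$ and $\Sha(A)$ are finite. Then $A(F)=A(\Q)$.
\end{pro}

\begin{proof}
Take a symmetric ample line bundle on $A$, form the tensor product of its translates by all points of $A(\Q)$, and let $\mathcal L$ be a high power of this product. Then $\mathcal L$ is symmetric, is invariant under translation by $A(\Q)$, and gives a projectively normal embedding $A\subseteq\PP^k$. Every point of $A(F)$ is an $R$-point of the closure of $A$ in $\PP^k_\Z$.

\smallskip
1) We show that $A(F)=A(\Q)+3A(F)$. Let $s$ be the order of the $3$-primary part of $\Sha(A)$, put $m=3s$, and write $\kappa_m$ for the Kummer map of multiplication by $m$. Let $P\in A(F)$. Proposition \ref{pro:fibre}, applied to the $A[m]$-torsor $[m]:A\to A$, gives $\xi\in H^1(\Q,A[m])$ restricting to $\kappa_m(P)$ over $F$ and to $\kappa_m(P_\ell)$ over each $\Q_\ell$. Its image $\bar\xi\in H^1(\Q,A)$ vanishes at all primes, and also at the real place since $m$ is odd. So $\bar\xi\in\Sha(A)[m]$, and $s\bar\xi=0$.

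Let $\xi'$ be the image of $\xi$ under $[s]:A[m]\to A[3]$. It maps to $s\bar\xi=0$ in $H^1(\Q,A)$, so $\xi'=\kappa_3(T)$ for some $T\in A(\Q)$. Over $F$ it restricts to $\kappa_3(P)$. Hence $P-T\in3A(F)$.

\smallskip
2) We show that $H(P)^9=O(H(3P+T))$ for $P\in A(F)$ and $T\in A(\Q)$. The map $P\mapsto3P+T$ pulls $\mathcal L$ back to $\mathcal L^9$. It is therefore given by forms $f_0,\dots,f_k$ of degree $9$ over $\Z$ with no common zero on $A$. By the Nullstellensatz, there are positive integers $D,\nu$ and forms $g_{ij}$ of degree $\nu-9$ over $\Z$ such that
$$Dx_j^\nu=\sum_ig_{ij}f_i\quad\text{on }A\qquad(0\leq j\leq k).$$
Substitute coprime coordinates $x$ of $P$. The identities show that the greatest common divisor of the $f_i(x)$ divides $D$, and that $H(P)^9=O(\max|f_i(x)|)$. This gives the claim.

\smallskip
3) Suppose that $A(F)\neq A(\Q)$. Since $A(\Q)$ is finite, the nonzero vectors representing points of $A(\RF)\setminus A(\Q)$ form a semialgebraic set. Lemma \ref{lm:min} with $h=\max|x_j|$ gives $P\in A(F)\setminus A(\Q)$ such that $H(P)<2H(P')$ for all $P'\in A(F)\setminus A(\Q)$. By 1), write $P=3P'+T$. Then $P'\notin A(\Q)$, so $H(P')$ is not finite. But 2) gives $H(P')^9=O(H(P'))$, a contradiction.
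\end{proof}

Such abelian varieties are supplied by the theorem of Kolyvagin and Logachev \cite{KL89}, completed by \cite{BFH90,MM91}: \emph{if $g$ is a newform of weight $2$ on $\Gamma_0(N)$ with $L(g,1)\neq0$, then the associated quotient $A_g$ of $J_0(N)$ has $A_g(\Q)$ and $\Sha(A_g)$ finite.}

\begin{cor}\label{cor:modular}
Let $X$ be a smooth projective geometrically connected curve over $\Q$ with a nonconstant $\Q$-morphism to a modular curve $X_0(N)$ of positive genus. Then $X(F)=X(\Q)$.
\end{cor}

\begin{proof}
As the genus is positive, the divisor $(0)-(\infty)$ on $X_0(N)$ is not principal. By Abel's theorem, $\int_0^{i\infty}f(z)\,dz\neq0$ for some $f\in S_2(\Gamma_0(N))$. This space is spanned by forms $g(kz)$, with $g$ a newform of level dividing $N$, and the integral of $g(kz)$ is a multiple of $L(g,1)$. So $L(g,1)\neq0$ for one such $g$.

We obtain a nonconstant morphism $X\to A_g$ over $\Q$. By Proposition \ref{pro:rank0}, every point of $X(F)$ lies in the fibre over a rational point. That fibre is finite over $\Q$, so the point is algebraic over $\Q$. By Lemma \ref{lm:bezout} it is rational.
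\end{proof}

In particular, the corollary applies to the elliptic curves
\begin{equation}\label{eq:three}
x^3+y^3=z^3,\qquad v^2=u^3-u,\qquad v^2=u^3+1,
\end{equation}
which are isogenous over $\Q$ to $X_0(27)$, $X_0(32)$ and $X_0(36)$, respectively.

\section{Provability of FLT}\label{sect:FLT}

We show that $\B\models\FLT_n$ for every $n\geq3$. It suffices to consider $n=4$ and odd primes $n$. Since FLT is true in $\N$, it is enough to prove that every solution in $R$ is proportional to a solution in $\Z$.

For $n=3$ this follows from Corollary \ref{cor:modular}. So it does for $n=4$, because $u=z^2/x^2$, $v=y^2z/x^3$ maps the Fermat quartic to the second curve in \eqref{eq:three}. From now on, let $n=p\geq5$ be prime.

We need the following case of Serre's modularity conjecture \cite{Ser87}, proved by Khare and Wintenberger \cite{KW09} (with \cite{Kis09}).

\begin{thm}\label{thm:serre}
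Let $\rho:\Gal(\overline\Q/\Q)\to\mathrm{GL}_2(\FF_p)$ be a continuous representation whose determinant is the cyclotomic character. Suppose that $\rho$ is unramified outside $2p$, finite flat at $p$, and unipotent on inertia at $2$. Then $\rho$ is reducible over $\FF_p$.
\end{thm}

Indeed, otherwise $\rho$ would be odd and absolutely irreducible, with Serre weight $2$ and conductor dividing $2$. It would then come from a nonzero element of $S_2(\Gamma_0(2))=0$.

We also recall two local facts from the theory of the Tate curve. Let $E$ be an elliptic curve over a complete discretely valued field with perfect residue field. Suppose that $E$ has good or multiplicative reduction, and let $\Delta$ be its minimal discriminant.
\begin{enumerate}[(T1)]
\item If the residue characteristic is not $p$, then inertia acts unipotently on $E[p]$. It acts trivially if $p\mid v(\Delta)$.
\item If the field is $\Q_p$ and $p\mid v(\Delta)$, then $E[p]$ is finite flat \cite[\S\S2.8--2.9]{Ser87}.
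\end{enumerate}

\begin{constr}
{\bf Construction.}
Suppose that $P=(a,b,c)\in R^3$ satisfies
$$a^p+b^p+c^p=0,\qquad abc\neq0.$$
Dividing by a greatest common divisor, we may assume that $a,b,c$ generate the unit ideal. Exactly one of them is even. After a permutation and a change of sign, $b$ is even and $a\equiv-1\pmod4$.

Let $\X$ be the complement of the locus $t_1=t_2=t_3=0$ in
$$\operatorname{Spec}\Z[t_1,t_2,t_3]/(t_1^p+t_2^p+t_3^p).$$
Then $P\in\X(R)$, and $X=\X_\Q$ is a smooth, geometrically irreducible surface. Over its open subset $X^\circ$ given by $t_1t_2t_3\neq0$ we have the Frey curve
$$E:\quad y^2=x(x-t_1^p)(x+t_2^p),$$
with invariants
\begin{equation}\label{eq:inv}
\Delta=16(t_1t_2t_3)^{2p},\qquad c_4=16(t_1^{2p}+t_1^pt_2^p+t_2^{2p}).
\end{equation}
Although $P\in X^\circ(F)$, the points $P_\ell$ may lie outside $X^\circ$. We therefore extend the $p$-torsion of $E$ to all of $X$.
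\end{constr}

\begin{lm}\label{lm:extend}
$E[p]$ extends to a finite \'etale group scheme $Y$ over $X$.
\end{lm}

\begin{proof}
At a generic point of the divisor $X\setminus X^\circ$, the residue characteristic is $0$ and exactly one $t_i$ vanishes. By \eqref{eq:inv}, $c_4$ is a unit there and $p\mid v(\Delta)$. So the reduction is multiplicative, and $E[p]$ is unramified by (T1). By purity of the branch locus \cite[X.3.1]{SGA1}, the normalization $Y$ of $X$ in $E[p]$ is \'etale over $X$. Since $X$ is normal, morphisms between its finite \'etale covers extend uniquely from $X^\circ$ to $X$. In particular, the group law extends.
\end{proof}

Proposition \ref{pro:fibre} now gives a finite group scheme $W$ over $\Q$ with $W_F\cong E_P[p]$. Let
$$\rho:\Gal(\overline\Q/\Q)\to\mathrm{GL}_2(\FF_p)$$
be the representation on $W(\overline\Q)$. Its pull-back to $\Gal(\CF/F)$ is the representation on $E_P[p]$. As $\Gal(\CF/F)$ maps onto $\Gal(\overline\Q/\Q)$, the Weil pairing shows that $\det\rho$ is the cyclotomic character.

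\begin{lm}\label{lm:reducible}
The representation $\rho$ is reducible.
\end{lm}

\begin{proof}
We check the local conditions of Theorem \ref{thm:serre}. Fix a prime $\ell$. The scheme of group isomorphisms between $Y$ and the constant family $W\times X$ is finite \'etale over $X$. By Proposition \ref{pro:fibre}, it has a $\Q_\ell$-point above $P_\ell$. By the $\ell$-adic inverse function theorem, it has one above every point of $X(\Q_\ell)$ close to $P_\ell$. Since $X$ is smooth, $X^\circ(\Q_\ell)$ is dense in $X(\Q_\ell)$. Hence there is $P'=(a',b',c')\in X^\circ(\Q_\ell)$, with coordinates in $\Z_\ell$, such that
$$P'\equiv P_\ell\pmod{\ell^2}\qquad\text{and}\qquad W_{\Q_\ell}\cong E_{P'}[p].$$
At most one of $a',b',c'$ is divisible by $\ell$.

If $\ell$ is odd, \eqref{eq:inv} shows that the equation of $E_{P'}$ is minimal, that its reduction is good or multiplicative, and that $p\mid v(\Delta)$. By (T1) and (T2), $\rho$ is unramified at $\ell$ if $\ell\neq p$, and finite flat if $\ell=p$.

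If $\ell=2$, put $\alpha=(a')^p$ and $\beta=(b')^p$. Then $\alpha\equiv-1\pmod4$ and $32\mid\beta$. The substitution $x=4u$, $y=8w+4u$ gives the integral equation
$$w^2+uw=u^3+\frac{\beta-\alpha-1}{4}\,u^2-\frac{\alpha\beta}{16}\,u,$$
whose invariant $c_4=\alpha^2+\alpha\beta+\beta^2$ is a unit. So the reduction is good or multiplicative, and inertia acts unipotently by (T1).
\end{proof}

\begin{lm}
The ratios $b/a$ and $c/a$ lie in $\Q$.
\end{lm}

\begin{proof}
By Lemma \ref{lm:reducible}, $E_P$ has a subgroup of order $p$ defined over $F$. It also has two distinct $F$-rational points $T_1,T_2$ of order $2$. Put $E'=E_P/\langle T_1\rangle$. The dual isogeny $E'\to E_P$ maps $E'[2]$ onto $\langle T_1\rangle$, so the preimage of $\langle T_2\rangle$ is cyclic of order $4$. Thus $E'$ has a cyclic subgroup of order $4p$ defined over $F$, and it gives a noncuspidal point of $X_0(4p)(F)$.

The genus of $X_0(4p)$ is $(p-3)/2>0$, so $j(E')\in\Q$ by Corollary \ref{cor:modular}. The invariant of the isogenous curve,
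$$j(E_P)=2^8\,\frac{(1+\lambda+\lambda^2)^3}{\lambda^2(1+\lambda)^2},\qquad\lambda=(b/a)^p,$$
is therefore algebraic over $\Q$. Hence so are $b/a$ and $c/a$, and Lemma \ref{lm:bezout} applies.
\end{proof}

This contradicts FLT in the standard model. Since $\B$ was an arbitrary model of $\Desc$, the completeness theorem and Lemma \ref{lm:theories} give our main result.

\begin{thm}\label{thm:FLT}
For every $n\geq3$, the sentence $\FLT_n$ is provable in $\Desc$. Hence it is provable in $\IE$ and in $S^1_2$, and therefore in $\mathrm I\Delta_0$, $\mathrm{EFA}$ and $\mathrm{PA}$.
\end{thm}

The propositional translations of a universal theorem of $S^1_2$ have extended Frege proofs of polynomial size, by the theorems of Cook and Buss (see \cite[Section 9.2]{Kra95}). So we also obtain:

\begin{cor}\label{cor:EF}
Fix $n\geq3$. The tautologies expressing that $x^n+y^n\neq z^n$ for all positive integers $x,y,z$ of at most $k$ bits have extended Frege proofs of size polynomial in $k$.
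\end{cor}

\section{Catalan's Conjecture}\label{sect:Catalan}

For $m,n\geq2$, let $\Cat_{m,n}$ be the sentence saying that $x^m=y^n+1$ has no solution with $x,y>1$, apart from $x=3$, $y=2$ when $(m,n)=(2,3)$.

\begin{thm}\label{thm:Cat}
For all $m,n\geq2$, the sentence $\Cat_{m,n}$ is provable in $\Desc$, and hence in $\IE$ and in $S^1_2$.
\end{thm}

Standard solutions are covered by Mih\u ailescu's theorem \cite{Mih04}. It thus suffices to derive a contradiction from
\begin{equation}\label{eq:cat}
x^p-y^q=1,\qquad p,q\text{ prime},\qquad x,y\in R\setminus\Z.
\end{equation}
Here $x$ and $y$ are transcendental over $\Q$. We have $p\neq q$, since otherwise $x-y=\pm1$ and $y$ would be algebraic. If $p$ and $q$ are odd, then $(-y)^q-(-x)^p=1$, so their roles can be interchanged.

Two elementary facts will be used repeatedly. First, if a nonzero $q$-th power in $R$ is a product of two coprime factors, then each factor is a $q$-th power up to sign. Second, for distinct coprime $u,v\in R$, the greatest common divisor of $u-v$ and $(u^p-v^p)/(u-v)$ divides $p$.

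The next lemma replaces the finiteness of the class group and the unit theorem.

\begin{lm}\label{lm:kummer}
Let $K$ be a number field, $q$ a prime and $\Lambda=\OO_K[1/N]\otimes_\Z R$. Let $\alpha,\beta,z\in\Lambda$ be nonzero, with $\alpha\beta=z^q$ and $(\alpha,\beta)=\Lambda$. Then there is $\delta\in K^\times$ such that $\alpha/\delta$ is a $q$-th power in $KF$ and, for every prime $\mathfrak l\nmid N$ of $K$:
\begin{enumerate}[a)]
\item $q\mid v_{\mathfrak l}(\delta)$;
\item if the image $\alpha_{\mathfrak l}$ of $\alpha$ in the completion $\OO_{K,\mathfrak l}$ is a unit, then $\alpha_{\mathfrak l}/\delta$ is a $q$-th power in $K_{\mathfrak l}$.
\end{enumerate}
\end{lm}

\begin{proof}
Put $N'=Nq\,|\mathrm{disc}\,K|$. Over $\Lambda[1/N']$, consider the $\mu_q$-torsor $w^q=\alpha$ where $\alpha$ is invertible, and the $\mu_q$-torsor $w_1^q=\beta^{-1}$ where $\beta$ is invertible. They glue by $w=zw_1$ to a torsor over $\Lambda[1/N']$, which is finite \'etale over $R[1/N']$. By Theorem \ref{thm:etale}, it descends to a $\mu_q$-torsor over $\OO_K[1/N']$. Let $\delta$ represent its class in $H^1(K,\mu_q)=K^\times/K^{\times q}$.

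Base change to $KF$ shows that $\alpha/\delta$ is a $q$-th power. For $\mathfrak l\nmid N$, one of $\alpha_{\mathfrak l},\beta_{\mathfrak l}$ is a unit. Base change to $K_{\mathfrak l}$ shows that $\delta$ has the class of $\alpha_{\mathfrak l}$ or of $\beta_{\mathfrak l}^{-1}$, respectively. This gives a) and b).
\end{proof}

We also need Runge's method, in the following form.

\begin{lm}\label{lm:runge}
Let $q$ be a prime and $K$ a real Galois number field, with $K=\Q$ if $q=2$. Let $f\in K[T]$ be monic of degree $qk$, and let $t\in R\setminus\Z$. If $f(t)$ is a $q$-th power in $KF$, then $f$ is a $q$-th power in $K[T]$.
\end{lm}

\begin{proof}
There is a monic $g\in K[T]$ of degree $k$ with $\deg(f-g^q)<(q-1)k$. Write $f(t)=w^q$; if $q=2$, give $w$ the sign of $g(t)$. For each $\sigma\in\Gal(KF/F)$, the element $\sigma(w/g(t))\in\RF$ is positive and its $q$-th power is $1+O(t^{-k-1})$. Hence $\sigma(w-g(t))=O(1/t)$.

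For a suitable $0<m\in\N$, the element $m(w-g(t))$ is integral over $R$. Its norm is infinitesimal, so it is zero. Thus $f(t)=g(t)^q$, and $f=g^q$ because $t$ is transcendental.
\end{proof}

\begin{lm}\label{lm:small}
In \eqref{eq:cat} we have $p,q\geq5$.
\end{lm}

\begin{proof}
1) The case $p=2$, $q=3$ is excluded by Corollary \ref{cor:modular} and \eqref{eq:three}.

\smallskip
2) Let $p=2$ and $q\geq5$. We follow Chein \cite{Che76}. If $q\nmid x$, then $y+1$ is coprime to $(y^q+1)/(y+1)$, so $y+1=t^2$. This contradicts Lemma \ref{lm:runge}, because $(T^2-1)^q+1$ has a simple root and is not a square. So $q\mid x$. Also $x$ is odd, as otherwise $x-1$ and $x+1$ would be nonstandard $q$-th powers differing by $2$.

Changing the sign of $x$, assume $x\equiv1\pmod4$. Then $(x+1)/2=a^q$ and $2(x-1)=b^q$ with $a,b$ coprime, and
$$(a^2)^q-b^q=\bigl((x-3)/2\bigr)^2.$$
The right side is prime to $q$, so $a^2-b$ is a square. But $(b/a)^q$ is infinitely close to $4$, whence $0<|b|<\frac32|a|$. Thus $a^2-b$ differs from $a^2$ and lies strictly between $(|a|-1)^2$ and $(|a|+1)^2$, a contradiction.

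\smallskip
3) Up to symmetry, there remain the case $q=2$ and the case $p=3$, $q\geq5$. In the first, put $(t,\zeta,N,k)=(y,i,2,p)$. In the second, put $(t,\zeta,N,k)=(x,e^{2\pi i/3},3,q)$. Let $K=\Q(\zeta)$, and apply Lemma \ref{lm:kummer} to the factor $t-\zeta$ of $y^2+1=x^p$ or of $x^3-1=y^q$. Since $\Z[\zeta]$ is a principal ideal domain, we may take for $\delta$ a root of unity times a power of $1-\zeta$. Then $\delta/\bar\delta$ is a root of unity of order prime to $k$. Hence
$$(t-\zeta)/(t-\bar\zeta)=\alpha^k\qquad\text{for some }\alpha\in KF.$$

Choose $u\in\CF$ with $u^k=t-\bar\zeta$. Both $u$ and $u\alpha$ are integral over $R$, and $u\alpha-u$ divides $(u\alpha)^k-u^k=\bar\zeta-\zeta$ in the integral closure of $R$. So the norm $|\gamma|^2\in R$ of
$$\gamma=(u\alpha-u)^k=(t-\bar\zeta)(\alpha-1)^k$$
divides a nonzero standard integer. Thus $\gamma$ is finite and $|\gamma|\geq1$. The finiteness of $\gamma$ makes $\alpha-1$ infinitesimal. As $\alpha^k=1+O(1/t)$, we get $\alpha-1=O(1/t)$. But then $\gamma$ is infinitesimal, a contradiction.
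\end{proof}

Next come the relations of Cassels.

\begin{lm}\label{lm:cassels}
The element $p(x-1)$ is a $q$-th power in $R$, and $q\mid x$.
\end{lm}

\begin{proof}
Let $\Phi=(x^p-1)/(x-1)$. If $p\nmid x-1$, then $x-1$ is coprime to $\Phi$, so $x-1=t^q$. This contradicts Lemma \ref{lm:runge} for $f=(T^q+1)^p-1$, which has a simple root. Hence $p\mid x-1$, and so $\Phi\equiv p\pmod{p^2}$. The factors $p(x-1)$ and $\Phi/p$ of $y^q$ are then coprime, which gives the first claim. We also get $p\mid y$, and by symmetry $q\mid x$.
\end{proof}

\begin{constr}
{\bf Cyclotomic fields.}
Let $\zeta$ be a primitive $p$-th root of unity, $K=\Q(\zeta)$, and $K^+$ its maximal real subfield. Let $G=\Gal(K/\Q)=\Gal(KF/F)$, let $\iota\in G$ be complex conjugation, and put $r=(p-1)/2$. Let $U=\Z[\zeta,1/p]^\times$, and let $U'$ be the subgroup generated by the conjugates of $1-\zeta$. We use three facts about these standard objects; all are treated in \cite{Sch08}.
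\begin{enumerate}[(C1)]
\item The group $U^{1-\iota}$ consists of $2p$-th roots of unity. If $q\nmid p-1$, then $U/U^q$ is isomorphic to the $G$-module $\FF_q[G/\langle\iota\rangle]$ (by Dirichlet's unit theorem).
\item (Stickelberger; see \cite[Chapter 9]{Sch08}.) There are linearly independent elements $\theta_1,\dots,\theta_r\in\Z[G]$ with all coefficients $\pm1$, each of the form $(1-\iota)\theta'$ with $\theta'\in\Z[G]$ annihilating the class group $\Cl(K)$.
\item (Thaine \cite{Tha88}.) If $q\nmid p-1$, then every element of $\Z_q[G]$ annihilating the $q$-part of the finite group $U/U'$ annihilates the $q$-part of $\Cl(K^+)$.
\end{enumerate}
Let $V\subseteq K^\times/K^{\times q}$ consist of the classes whose valuations at all primes $\mathfrak l\nmid p$ are divisible by $q$. Taking $q$-th roots of ideals gives an exact sequence of $G$-modules
\begin{equation}\label{eq:V}
1\to U/U^q\to V\to\Cl(K)[q]\to1.
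\end{equation}
By (C1) and (C2), each $\theta_j$ annihilates $V$.

The factors $x-\zeta$ and $(x^p-1)/(x-\zeta)$ of $y^q$ generate an ideal containing $p$. Lemma \ref{lm:kummer} with $N=p$ thus gives $\delta\in V$ whose class modulo $q$-th powers in $KF$ is that of $x-\zeta$. We write $K_q=K\otimes\Q_q$. The ring $\Z[\zeta]/(q)$ is reduced, so for $u,v\in\Z[\zeta]\otimes\Z_q$ we have
\begin{equation}\label{eq:lift}
u^q\equiv v^q\pmod q\quad\Longrightarrow\quad u^q\equiv v^q\pmod{q^2}.
\end{equation}
\end{constr}

\begin{lm}\label{lm:wief}
We have $q^2\mid x$, and $\delta$ is a $q$-th power in $K_q$.
\end{lm}

\begin{proof}
Put $\eta=1-x_q\zeta^{-1}$. Since $q\mid x$, the element $x_q-\zeta=-\zeta\eta$ is a unit, and $-\zeta$ is a $q$-th power. By Lemma \ref{lm:kummer} b), $\delta$ and $\eta$ agree modulo $q$-th powers in $K_q$. Hence $\eta^{\theta_1}$ is a $q$-th power, and \eqref{eq:lift} gives $\eta^{\theta_1}\equiv1\pmod{q^2}$. Expanding, we get
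$$x_q\sum_{\sigma\in G}\pm\,\sigma(\zeta^{-1})\equiv0\pmod{q^2}.$$
The conjugates of $\zeta$ form a basis of $\Z[\zeta]$, so $q^2\mid x$. Then $\eta\equiv1\pmod{q^2}$, and so $\eta$ is a $q$-th power.
\end{proof}

\begin{lm}\label{lm:minus}
We have $q<2(p-1)^2$ and, symmetrically, $p<2(q-1)^2$.
\end{lm}

\begin{proof}
Let $I=\bigoplus\Z\theta_j$. For $\theta\in I$ we have $\delta^\theta=1$, so $(x-\zeta)^\theta=\alpha_\theta^q$ with $\alpha_\theta\in KF$. This root is unique, as $KF$ contains no primitive $q$-th root of unity. The coefficients of $\theta$ sum to $0$, so every conjugate of $\alpha_\theta^q$ is $1+O(1/x)$. Therefore all conjugates of $\alpha_\theta$ are finite, and
$$\alpha_\theta=\psi(\theta)+O(1/x)$$
for a unique $q$-th root of unity $\psi(\theta)\in\CF$. The map $\psi$ is a homomorphism.

Suppose that $q>2(p-1)^2=8r^2$. Put $s=\lfloor q/(2r^2)\rfloor$, so that $s\geq4$ and $2r^2s<q<2r^2(s+1)$. Consider the elements $\sum c_j\theta_j$ with $\sum|c_j|\leq s$ and at most two nonzero $c_j$. Since $s(s-1)\geq2s+4$ and $r\geq2$, their number is
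$$1+2rs+r(r-1)s(s-1)\;\geq\;1+2r^2s+4r(r-1)\;>\;q.$$
Two of them have the same image under $\psi$. Their difference $\theta\neq0$ satisfies $\psi(\theta)=1$. We can write $\theta=\theta^+-\theta^-$, where $\theta^+$ and $\theta^-$ have nonnegative coefficients with the same sum $k\leq2rs$.

Put $\gamma=(x-\zeta)^{\theta^-}(\alpha_\theta-1)^q\in KF$. It is nonzero, because $x$ is transcendental. It is integral over $R$, being the $q$-th power of a difference of $q$-th roots of $(x-\zeta)^{\theta^+}$ and $(x-\zeta)^{\theta^-}$. Both $\alpha_\theta-1$ and its image under $\iota$ are $O(1/x)$, and the other conjugates are finite. So the norm of $\gamma$ is $O(x^{2rk-2q})$. As $rk\leq2r^2s<q$, this is infinitesimal, a contradiction.
\end{proof}

\begin{lm}\label{lm:plus}
If $p>q$, then $q\mid p-1$.
\end{lm}

\begin{proof}
First, $1+\zeta$ is not a $q$-th power in $K_q$. Otherwise its conjugate $1+\zeta^q$ would be one too, and \eqref{eq:lift} would give $(1+\zeta)^q\equiv1+\zeta^q\pmod{q^2}$. This says that $\sum_{j=1}^{q-1}\binom qj\zeta^j\equiv0\pmod{q^2}$, which is false because $\zeta,\dots,\zeta^{q-1}$ are part of a basis of $\Z[\zeta]$.

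Suppose that $q\nmid p-1$. Then $\FF_q[G]$ is a product of fields. Choose a primitive idempotent $\varepsilon$ such that $(1+\zeta)^\varepsilon$ is nontrivial in $K_q^\times/K_q^{\times q}$. By (C1), $\iota\varepsilon=\varepsilon$. Since $1+\zeta=(1-\zeta^2)/(1-\zeta)$ has norm $1$, the idempotent $\varepsilon$ does not belong to the trivial character. So its coefficients sum to $0$.

By (C1), the module $(U/U^q)^\varepsilon$ is simple. It is therefore generated by $(1+\zeta)^\varepsilon$, and it embeds in $K_q^\times/K_q^{\times q}$. As $1+\zeta\in U'$, Nakayama's lemma shows that the idempotent of $\Z_q[G]$ lifting $\varepsilon$ annihilates the $q$-part of $U/U'$. By (C3), it annihilates the $q$-part of $\Cl(K^+)$, which is the subgroup fixed by $\iota$ in the $q$-part of $\Cl(K)$. Thus $\Cl(K)[q]^\varepsilon$ is trivial, and \eqref{eq:V} gives $V^\varepsilon=(U/U^q)^\varepsilon$. Lemma \ref{lm:wief} now implies $\delta^\varepsilon=1$.

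Lift $\varepsilon$ to $\sum n_\sigma\sigma\in\Z[G]$ with $0\leq n_\sigma<q$, and put $f=\prod_\sigma(T-\sigma\zeta)^{n_\sigma}$. This polynomial lies in $K^+[T]$, has degree divisible by $q$, and is not a $q$-th power. But $\delta^\varepsilon=1$ gives $f(x)=w^q$ with $w\in KF$. By the uniqueness of $q$-th roots in $KF$, the element $w$ is fixed by $\iota$, so $w\in K^+F$. This contradicts Lemma \ref{lm:runge}.
\end{proof}

To finish, assume by symmetry that $p>q$. By Lemmas \ref{lm:cassels} and \ref{lm:wief}, $p$ is a $q$-th power modulo $q^2$. By Lemma \ref{lm:plus}, $p\equiv1\pmod q$, so \eqref{eq:lift} gives $p\equiv1\pmod{q^2}$. Since $p$ is odd, $p>2q^2$, contrary to Lemma \ref{lm:minus}. The proof of Theorem \ref{thm:Cat} is complete.

\section{Variable exponents}\label{sect:variable}

Our results restrict the exponents at which FLT can fail in a model with an exponential, however weak that exponential is. Following \cite{GK16}, let $\mathcal A\subseteq\B$ be a substructure satisfying Presburger arithmetic, and let $e:B\times A\to B$ be a function. We assume only that $e(x,y+z)=e(x,y)e(x,z)$, and that $e(x,y)\neq0$ for $x\neq0$.

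\begin{cor}
If $e(a,n)+e(b,n)=e(c,n)$ with $a,b,c>0$, then $n$ has no standard divisor greater than $2$.
\end{cor}

\begin{proof}
If $n=km$ with $k\geq3$ standard, then $m\in A$, and $e(a,m)$, $e(b,m)$, $e(c,m)$ violate $\FLT_k$.
\end{proof}

This agrees with the counterexamples in \cite{GK16}, whose exponents are congruent to $1$ modulo every positive standard integer. Likewise, if FLT fails in a model of EFA, then it fails there only at nonstandard exponents.

Our method does not reach such exponents. For a nonstandard prime $p$, the $p$-torsion of the Frey curve is no longer finite when seen from outside, and Theorem \ref{thm:etale} does not apply. Friedman's conjecture for the full statement of FLT is therefore not settled here. The dependence on the exponent is already visible in Lemma \ref{lm:hermite}, which uses a new instance of \eqref{eq:desc} in each dimension. This suggests an intermediate question.

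\begin{open}
Is there a finite fragment of $\IE$, or of $\mathrm I\Delta_0$, that proves $\FLT_n$ for every $n\geq3$?
\end{open}

\end{document}
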